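\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}

\title[Virtual splittings of automorphism groups of free groups]{Virtual splittings of the automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F28, 20E36, 20E08, 20F65}

\begin{document}

\begin{abstract}
We prove that the surjection $\Aut(F_n)\to\Out(F_n)$ has a section over a subgroup of finite index if and only if $n\leq 3$.
For $n=3$, we determine all subgroups of finite index over which a section exists: they are those contained in one of eight subgroups of index eight.
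As an application, we show that $\Out(F_3)$ embeds in $\Aut(F_{10})$, and in $\Out(F_m)$ for every $m\geq 10$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F_n$ be the free group of rank $n\geq 2$.
We identify $F_n$ with its group of inner automorphisms, so that there is an exact sequence
\begin{equation}\label{exact}
1\longrightarrow F_n\longrightarrow \Aut(F_n)\stackrel{\pi}{\longrightarrow}\Out(F_n)\longrightarrow 1.
\end{equation}
A \textit{section} over a subgroup $\Gamma$ of $\Out(F_n)$ is a homomorphism $s\colon\Gamma\to\Aut(F_n)$ such that $\pi\circ s$ is the inclusion.
We call $\Gamma$ \textit{liftable} if it has a section, and we say that the sequence~(\ref{exact}) \textit{virtually splits} if some subgroup of finite index is liftable.

The sequence~(\ref{exact}) is the analogue for free groups of the Birman exact sequence of a closed surface~\cite{Birman}.
In genus two, the Birman exact sequence virtually splits, since one can mark a Weierstrass point.
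Chen and Salter~\cite{Chen-Salter}, building on work of Mess~\cite{Mess}, proved that it does not virtually split in genus at least four.

When $n=2$, the sequence~(\ref{exact}) virtually splits because $\Out(F_2)\cong\mathrm{GL}_2(\Z)$ is virtually free.
For general $n$, Bridson and Vogtmann~\cite{BV2} studied the quotient of~(\ref{exact}) with kernel $H_1(F_n;\Z/r\Z)$, and proved that it splits exactly when $r$ is coprime to $n-1$.
Hence the whole group $\Out(F_n)$ is not liftable for $n\geq 3$.
This does not decide the question for subgroups of finite index, and we know of no earlier solution of that problem.

A related problem concerns maps between outer automorphism groups.
Bridson and Vogtmann~\cite{BV1} asked for which $m$ the group $\Out(F_n)$ embeds in $\Out(F_m)$, what the least such $m>n$ is, and whether an embedding exists for all sufficiently large $m$.
Bogopolski and Puga~\cite{Bogopolski-Puga} and Bridson and Vogtmann~\cite{BV2} used finite covers of graphs to construct embeddings for a sparse set of values of $m$.
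For $n=3$, the smallest value that they obtain is $m=55$.
In the other direction, Khramtsov~\cite{Khramtsov} and Kielak~\cite{Kielak} showed that $\Out(F_3)$ does not embed in $\Out(F_4)$ and in $\Out(F_5)$, respectively.

In this paper, we solve the virtual splitting problem in every rank, and we apply the solution to the embedding problem in rank three.
The results on splitting are the following two theorems.

\begin{thm}\label{thm_split}
For $n\geq 2$, the sequence~(\ref{exact}) virtually splits if and only if $n\leq 3$.
\end{thm}

\begin{thm}\label{thm_three}
The group $\Out(F_3)$ acts transitively on a set $\Omega$ of eight elements in such a way that a subgroup of finite index is liftable if and only if it fixes an element of $\Omega$.
\end{thm}

In particular, $\Aut(F_3)$ has a subgroup of index eight of the form $F_3\rtimes\Gamma$, where $\Gamma$ has index eight in $\Out(F_3)$.
The result on embeddings is as follows.

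\begin{thm}\label{thm_embed}
\begin{enumerate}
\item The group $\Out(F_3)$ embeds in $\Aut(F_{10})$, and in $\Out(F_m)$ for every $m\geq 10$.
\item A subgroup of index eight in $\Out(F_3)$ embeds in $\Out(F_m)$ for every $m\geq 4$.
\end{enumerate}
\end{thm}

Thus the last of the questions of Bridson and Vogtmann above has a positive answer for $n=3$, and the least $m>3$ lies between $6$ and $10$.
We do not determine this least value, and we do not treat the embedding problem for $n\geq 4$.

The sections in rank three come from a parity count.
A graph of rank three has eight orientations in which every vertex has odd indegree, and each of them has exactly one vertex of indegree three.
This vertex serves as a base point.
Conversely, we show that any section over a subgroup of finite index orients the edges of all marked graphs, and that in rank at least four no orientation with the resulting properties exists.
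The count uses the divisor $\sum_v(\mathrm{indeg}(v)-1)v$ of an orientation, which is a standard object in the divisor theory of graphs (see~\cite{ABKS}).
The strategy of constraining a section by commuting twists is due to Mess and to Chen and Salter in the case of surfaces.

The paper is organized as follows.
Section~\ref{section_prelim} recalls marked graphs, free splittings, and two kinds of twists.
In Section~\ref{section_three}, we construct the set $\Omega$ and the sections (Proposition~\ref{prop_action}), and prove Theorem~\ref{thm_embed}.
In Section~\ref{section_orientation}, we associate an orientation with an arbitrary section (Proposition~\ref{prop_orientation}).
In Section~\ref{section_liftable}, we use this orientation to prove Theorems~\ref{thm_split} and~\ref{thm_three}.

\section{Preliminaries}\label{section_prelim}

From now on, $n\geq 3$ and $F=F_n$.
For $z\in F$, we put $\iota_z(g)=zgz^{-1}$.
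We write $[\varphi]$ for the outer class of an automorphism $\varphi$, and call $\varphi$ a \textit{lift} of $[\varphi]$.
Automorphisms are composed from right to left.
An element of a free group is \textit{primitive} if it belongs to a basis.

\subsection{Marked graphs}\label{section_graphs}

A \textit{marked graph} is a finite connected graph $X$, without separating edges and with all vertices of valence at least three, together with an isomorphism $\pi_1(X)\cong F$ given up to inner automorphisms.
Equivalently, it is given by the universal cover $\widetilde X$ with its $F$-action, up to equivariant isomorphism.
Every edge, including a loop, has two \textit{ends} (half-edges).
A \textit{rose} is a marked graph with one vertex.
Each basis of $F$ defines a rose, whose universal cover is the Cayley tree of the basis, and every rose arises in this way.

Collapsing a forest in $X$ gives a marked graph $X'$ and an equivariant \textit{collapse map} $\widetilde X\to\widetilde X'$.
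There is at most one collapse map between two given trees of this kind.
Indeed, an oriented edge is determined by the partition of $\partial F$ which it induces, and a vertex is determined by its side of every edge.
Thus marked graphs and collapses form a poset $\K_n$, the spine of Outer space.

\begin{thm}[Culler and Vogtmann~\cite{Culler-Vogtmann}]\label{thm_CV}
The geometric realization of $\K_n$ is contractible.
\end{thm}

A \textit{Nielsen graph} is a marked graph with two vertices $x$ and $y$, three edges joining $x$ to $y$, and $n-2$ loops at $y$.
We call $x$ its \textit{trivalent vertex}.

\begin{lem}\label{lem_nielsen}
Any two roses are joined by a finite sequence of roses in which consecutive terms are collapses of a common Nielsen graph.
\end{lem}

\begin{proof}
By Nielsen's theorem, any two bases are related by permutations, inversions, and replacements of $x_1$ by $x_1x_2$.
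Permutations and inversions do not change the rose.
Let $e_1,e_2,e_3$ be the edges from $x$ to $y$ in a Nielsen graph.
Mark the graph by $x_1=\bar e_1e_3$, $x_2=\bar e_3e_2$, and the loops $x_3,\dots,x_n$, where a bar denotes the reversed edge.
Collapsing $e_3$ gives the rose of $(x_1,x_2,\dots,x_n)$, and collapsing $e_2$ gives the rose of $(x_1x_2,x_2,\dots,x_n)$.
\end{proof}

\subsection{Free splittings}\label{section_splittings}

A \textit{free splitting} is a simplicial tree $S$, not a point, with a minimal action of $F$ without inversions and with trivial edge stabilizers.
For $\varphi\in\Aut(F)$, let $S^\varphi$ be the same tree with $g\in F$ acting as $\varphi(g)$.
If $S^\varphi$ is equivariantly isomorphic to $S$, then the isomorphism is unique, because the action is minimal and fixes no end.
Hence such automorphisms $\varphi$ act on $S$, and $\iota_z$ acts as $z$.
We denote by $\Aut(F;S)$ the group of those which fix every vertex, edge, and end of $S/F$.

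We use the following standard facts about actions on trees without inversions~\cite{Serre}.
\begin{itemize}
\item An element either fixes a vertex (it is \textit{elliptic}) or translates along an axis (it is \textit{hyperbolic}). The axis lies in every invariant subtree.
\item A group fixes a vertex if it has a bounded orbit, or if it is finitely generated and all its elements are elliptic.
\item If a group fixes a vertex, then it fixes one in every invariant subtree. In particular, two commuting groups with fixed vertices have a common fixed vertex.
\end{itemize}

A \textit{loop splitting} is the Bass--Serre tree $T$ of a decomposition $F=A*\langle t\rangle$, viewed as an HNN extension of $A$.
Its vertices are the cosets $fA$, and the edge $f\in F$ runs from $fA$ to $ftA$.
The quotient $T/F$ is a loop.
We denote its initial end by $\eta_+$ and its terminal end by $\eta_-$, and call them the \textit{ends of $T$}.
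Replacing $t$ by $t^{-1}$ interchanges them.
At the vertex $A$, the outgoing edges are $u$ and the incoming edges are $ut^{-1}$, for $u\in A$.

For $g,h\in A$, the \textit{twist} $\mu(g,h)$ is the automorphism which fixes $A$ pointwise and sends $t$ to $g^{-1}th$ (compare~\cite{Levitt}).
The map $\mu\colon A\times A\to\Aut(F;T)$ is a homomorphism, and $\mu(g,h)$ commutes with $\iota_z$ for $z\in A$.
Since $A$ is non-abelian, $\pi\circ\mu$ is injective.

The stabilizer of the vertex $A$ in $\Aut(F;T)$ consists of the automorphisms $\varphi$ with $\varphi(A)=A$ and $\varphi(t)\in AtA$.
Those which restrict to inner automorphisms of $A$ are the products $\iota_z\mu(g,h)$ with $z,g,h\in A$.
It follows that $\pi(\mu(A\times A))$ is normal in $\pi(\Aut(F;T))$.

\begin{lem}\label{lem_fixed_edges}
The lifts of $[\mu(g,h)]$ which fix the vertex $A$ are the automorphisms $\iota_z\mu(g,h)$ with $z\in A$.
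Such a lift fixes the outgoing edge $u$ if and only if $z=ugu^{-1}$, and fixes the incoming edge $ut^{-1}$ if and only if $z=uhu^{-1}$.
\end{lem}

\begin{proof}
The first statement holds because $\mu(g,h)$ fixes the vertex $A$.
The automorphism $\iota_z\mu(g,h)$ sends the vertex $utA$ to $zug^{-1}tA$, and the vertex $ut^{-1}A$ to $zuh^{-1}t^{-1}A$.
This gives the second statement.
\end{proof}

Every edge $e$ of a marked graph $X$ defines a loop splitting $T_e$, obtained from $\widetilde X$ by collapsing all edges which do not lie over $e$.
Its vertex groups are the conjugates of $\pi_1(X-e)$, and its ends are identified with the ends of $e$.
Collapsing a forest which does not contain $e$ changes neither $T_e$ nor this identification.

\subsection{Twists along a loop of a marked graph}\label{section_loop_twists}

Let $X$ be a marked graph with a loop $a$ at a vertex $y$.
Let $S=S(X,a)$ be the free splitting obtained from $\widetilde X$ by collapsing the edges over $a$.
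Its vertices over $y$ have infinite cyclic stabilizers, and its other vertices have trivial stabilizers.
For each edge $e\neq a$, there is a collapse map $S\to T_e$, which is equivariant under $\Aut(F;S)$.

Let $H$ be the set of ends at $y$ of the edges other than $a$.
For $k=(k_\eta)\in\Z^H$, consider the homotopy equivalence of $X$ which fixes the vertices and the loop $a$, and sends every other oriented edge $e$ to
\[
a^{-k_\eta}\,e\,a^{k_{\eta'}}.
\]
Here $\eta$ and $\eta'$ are the initial and terminal ends of $e$, and $k$ is taken to be zero on ends which are not at $y$.

Choose a vertex $\tilde y$ of $S$ over $y$, and identify $F$ with $\pi_1(X,y)$ so that the stabilizer of $\tilde y$ is $\langle a\rangle$.
The homotopy equivalence then defines an element $D_k\in\Aut(F;S)$ which fixes $\tilde y$.
The class $[D_k]$ does not depend on $\tilde y$.
We write $\delta_\eta$ for the standard basis vectors of $\Z^H$, and put $\mathbf 1=\sum_{\eta\in H}\delta_\eta$.

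\begin{lem}\label{lem_D}
\begin{enumerate}
\item The map $k\mapsto D_k$ is a homomorphism, $D_k$ commutes with $\iota_a$, and $D_{\mathbf 1}=\iota_a^{-1}$.
\item The lifts of $[D_k]$ which fix $\tilde y$ are the automorphisms $\iota_a^jD_k$ with $j\in\Z$. Such a lift fixes an edge at $\tilde y$ over the end $\eta\in H$ if and only if $j=k_\eta$.
\item Let $\eta\in H$ be the initial end of an oriented edge $e$, and put $A=\pi_1(X-e,y)$. Then $a$ is primitive in $A$, and $D_{l\delta_\eta}=\mu(a^l,1)$ for all $l\in\Z$, with respect to a decomposition $F=A*\langle t\rangle$ defining $T_e$ for which $\eta_+=\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
The homotopy equivalences fix $a$, and their exponents add under composition.
For $k=\mathbf 1$, each passage of a loop from $y$ back to $y$ is conjugated by $a^{-1}$.
This proves (1).

The edges at $\tilde y$ over $\eta$ form a free $\langle a\rangle$-orbit, on which $D_k$ acts as $a^{-k_\eta}$.
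This proves (2).

For (3), let $t$ be the edge $e$ followed by a path in $X-e$ which returns to $y$.
Then $D_{l\delta_\eta}$ fixes $A$ pointwise and sends $t$ to $a^{-l}t$.
The element $a$ is primitive since it is a loop of the graph $X-e$.
\end{proof}

\section{A liftable subgroup of index eight in rank three}\label{section_three}

In this section $n=3$, so that a marked graph has two more edges than vertices.

\subsection{Odd orientations}

An orientation of the edges of a marked graph is \textit{odd} if every vertex has odd indegree.
A loop contributes one to the indegree of its vertex.
For any orientation,
\begin{equation}\label{eq_degree}
\sum_{v}\bigl(\mathrm{indeg}(v)-1\bigr)=2.
\end{equation}
If the orientation is odd, then every term of this sum is even and non-negative.
Hence exactly one vertex has indegree three, and all others have indegree one.
We call this vertex the \textit{center} of the odd orientation.

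\begin{lem}\label{lem_collapse}
Let $X\to X'$ be the collapse of a forest.
Restriction to the remaining edges is a bijection from the odd orientations of $X$ to those of $X'$, and the collapse sends center to center.
\end{lem}

\begin{proof}
By induction, we may assume that the forest is a single edge $e$, with distinct endpoints $u$ and $v$.
Let $w$ be its image in $X'$.
Fix an orientation of $X'$, and let $i_u$ and $i_v$ be the numbers of edges other than $e$ which point to $u$ and to $v$.
Then $w$ has indegree $i_u+i_v$.

If $i_u+i_v$ is odd, then exactly one orientation of $e$ makes the indegrees of $u$ and $v$ both odd, namely the one pointing to the vertex whose number is even.
If $i_u+i_v$ is even, then no orientation of $e$ does so.
This gives the bijection.
Finally, the term of $w$ in~(\ref{eq_degree}) is the sum of the terms of $u$ and $v$, so the center goes to the center.
\end{proof}

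All eight orientations of a rose are odd.
Therefore every marked graph has exactly eight odd orientations.

\subsection{Construction of the sections}

For a marked graph $X$, let $P(\widetilde X)$ be the set of pairs $(o,\tilde v)$, where $o$ is the lift to $\widetilde X$ of an odd orientation of $X$ and $\tilde v$ is a vertex over its center.
The group $F$ acts freely on $P(\widetilde X)$, and the orbits correspond to the eight odd orientations.
By Lemma~\ref{lem_collapse}, a collapse map induces an equivariant bijection $P(\widetilde X)\to P(\widetilde X')$.
These bijections are compatible with composition.

Let $\PP$ be the set of families $p=(p_{\widetilde X})$, with $p_{\widetilde X}\in P(\widetilde X)$, which are compatible with all collapse maps and equivariant isomorphisms.
Put $\Omega=\PP/F$.

\begin{prop}\label{prop_action}
The action of $F$ on $\PP$ is free, has eight orbits, and extends to an action of $\Aut(F)$.
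The induced action of $\Out(F)$ on $\Omega$ is transitive, and the stabilizer of each element of $\Omega$ is liftable.
\end{prop}

\begin{proof}
The sets $P(\widetilde X)$ and the bijections between them form a local system of sets on $\K_3$, that is, a covering space of its realization.
By Theorem~\ref{thm_CV}, this covering is trivial.
Hence the evaluation map $\PP\to P(\widetilde X)$ is an $F$-equivariant bijection for every $X$.
In particular, $F$ acts freely on $\PP$ with eight orbits.

For $\varphi\in\Aut(F)$, the trees $\widetilde X$ and $\widetilde X^\varphi$ have the same orbits, so $P(\widetilde X^\varphi)=P(\widetilde X)$ as sets.
Define
\[
(\varphi p)_{\widetilde X}=p_{\widetilde X^\varphi}.
\]
This is a compatible family, and the formula defines a left action since $(\widetilde X^\varphi)^\psi=\widetilde X^{\varphi\psi}$.
For $\varphi=\iota_z$, multiplication by $z$ is an equivariant isomorphism $\widetilde X\to\widetilde X^\varphi$.
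Thus $\iota_zp=zp$, and the action extends that of $F$.

The automorphisms which invert some of the elements of a basis preserve its rose and permute the eight orientations of the rose transitively.
Hence $\Out(F)$ is transitive on $\Omega$.

Finally, let $p\in\PP$ and let $\Gamma$ be the stabilizer of its orbit $\omega\in\Omega$.
Since $F$ acts simply transitively on $\omega$, each $\gamma\in\Gamma$ has exactly one lift $s(\gamma)$ which fixes $p$.
By uniqueness, $s$ is a homomorphism.
\end{proof}

By the first paragraph of the proof, an element of $\Omega$ is the same as a choice of an odd orientation on every marked graph, compatible with collapses.
Such a choice is determined by its value on any one marked graph.

\begin{rem}
The action can be written explicitly, although we will not need this.
Evaluation on the Cayley tree of a basis $(x_1,x_2,x_3)$ identifies $\PP$ with $\{\pm1\}^3\times F$, where $\varepsilon_i=1$ means that the $i$-th loop is oriented as $x_i$.
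An automorphism $\varphi$ which permutes and inverts the basis acts by the corresponding signed permutation on $\varepsilon$, and by $\varphi$ on $F$.
Let $\rho$ send $x_1$ to $x_1x_2$ and fix $x_2$ and $x_3$.
Transport through the Nielsen graph in the proof of Lemma~\ref{lem_nielsen} gives
\[
\rho\cdot(\varepsilon,g)=
\begin{cases}
\bigl((\varepsilon_1,-\varepsilon_1\varepsilon_2,\varepsilon_3),\ \rho(g)x_2^{-1}\bigr)&\text{if }\varepsilon_1=\varepsilon_2=1,\\
\bigl((\varepsilon_1,-\varepsilon_1\varepsilon_2,\varepsilon_3),\ \rho(g)\bigr)&\text{otherwise}.
\end{cases}
\]
\end{rem}

\subsection{Embeddings in higher rank}

The eight centers can be used simultaneously.
Geometrically, joining them to one new vertex gives a graph of rank ten with a canonical base point.
We carry this out algebraically.

\begin{proof}[Proof of Theorem~\ref{thm_embed}]
Let $U$ be the group with generators $[p,q]$ for $p,q\in\PP$ and relations
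\[
[p,q][q,r]=[p,r],\qquad [gp,gq]=[p,q]\qquad(p,q,r\in\PP,\ g\in F).
\]
The formula $\varphi[p,q]=[\varphi p,\varphi q]$ defines an action of $\Aut(F)$ on $U$.
Inner automorphisms act trivially by the second relation, so we obtain a homomorphism $\Out(F)\to\Aut(U)$.

Choose representatives $p_1,\dots,p_8$ of the $F$-orbits in $\PP$.
Let $y_2,\dots,y_8$ be a basis of $F_7$, and put $y_1=1$.
Since $F$ acts freely on $\PP$, the assignment
\[
[gp_i,hp_j]\longmapsto y_i^{-1}g^{-1}h\,y_j
\]
is well defined, and it respects the relations.
The resulting homomorphism $U\to F*F_7$ has an inverse, given by $g\mapsto[p_1,gp_1]$ and $y_j\mapsto[p_1,p_j]$.
Hence $U$ is free of rank ten, and $\kappa(g)=[p_1,gp_1]$ embeds $F$ as a free factor of $U$.

For $m\geq 10$, let $\Out(F)$ act on $F_m=U*F_{m-10}$, trivially on the second factor.
For $\varphi\in\Aut(F)$ and $c=[\varphi p_1,p_1]$, the relations give
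\[
\varphi(\kappa(g))=[\varphi p_1,\varphi(g)\varphi p_1]=c\,\kappa(\varphi(g))\,c^{-1}.
\]
Suppose that $\varphi$ acts on $F_m$ as conjugation by an element $u$.
Then $c^{-1}u$ normalizes the free factor $\kappa(F)$, and therefore lies in it.
The displayed formula now shows that $\varphi$ is inner.
Hence $\Out(F)\to\Out(F_m)$ is injective.
The case $m=10$ shows that $\Out(F)\to\Aut(U)$ is injective too, and (1) is proved.

By Proposition~\ref{prop_action}, a subgroup of index eight in $\Out(F_3)$ embeds in $\Aut(F_3)$.
For $m\geq 4$, extension by the identity embeds $\Aut(F_3)$ in $\Out(F_m)$, because $F_{m-3}$ and $F_3$ have no common non-trivial normalizing element in $F_3*F_{m-3}$.
This proves (2).
\end{proof}

\section{The orientation determined by a section}\label{section_orientation}

Throughout this section, $n\geq 3$, the subgroup $\Gamma$ has finite index in $\Out(F)$, and $s$ is a section over $\Gamma$.

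\subsection{Statement of the result}

Suppose that one of the two ends of every loop splitting has been chosen.
Then every marked graph is oriented, by letting each edge $e$ point to the chosen end of $T_e$.
These orientations are compatible with collapses.

\begin{prop}\label{prop_orientation}
There is a $\Gamma$-invariant choice of one end of every loop splitting with the following property.
In the resulting orientation of any Nielsen graph, the indegree of the trivalent vertex is one if $n\geq 4$, and is one or three if $n=3$.
\end{prop}

To prove this, we attach a rational weight to each end in Section~\ref{section_weights}, and compute the weights in Section~\ref{section_sum}.
The chosen ends will be those of non-zero weight.

\subsection{Weights of the ends of a loop splitting}\label{section_weights}

For a loop splitting $T$, put $\Gamma_T=\Gamma\cap\pi(\Aut(F;T))$.
The group $s(\Gamma_T)$ acts on $T$ without inversions.

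\begin{lem}\label{lem_fixed_vertex}
The group $s(\Gamma_T)$ fixes a vertex of $T$.
\end{lem}

\begin{proof}
Let $F=A*\langle t\rangle$ define $T$.
Choose a subgroup $K$ of finite index in $A$ such that $\pi(\mu(K\times K))\subset\Gamma$.
Let $G_+$ and $G_-$ be the images of $K\times1$ and $1\times K$ under $s\circ\pi\circ\mu$.
These are finitely generated and commute with each other.

Choose elements $h,h'\in[K,K]$ which do not commute.
We claim that $s([\mu(1,h)])$ and $s([\mu(1,h')])$ do not both fix a reduced path of length three pointwise.
Suppose that they do.
We may apply Lemma~\ref{lem_fixed_edges} at any vertex of the path, after conjugating by an inner automorphism which moves that vertex to $A$.
Since $h\neq1$, a lift of $[\mu(1,h)]$ cannot fix both an incoming and an outgoing edge at one vertex.
Hence the directions of the edges alternate along the path, and one of its two interior vertices has two distinct incoming edges $ut^{-1}$ and $u't^{-1}$ on the path.
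By Lemma~\ref{lem_fixed_edges}, the non-trivial element $u^{-1}u'$ commutes with both $h$ and $h'$.
Centralizers of non-trivial elements of $A$ are cyclic, so $h$ commutes with $h'$.
This contradiction proves the claim.

If an element of $G_+$ were hyperbolic, then $G_-$ would act on its axis by translations, and $[G_-,G_-]$ would fix the axis pointwise.
This contradicts the claim.
Hence all elements of $G_+$ are elliptic.
The same holds for $G_-$, as we see by replacing $t$ by $t^{-1}$.
Therefore $G_+G_-$ fixes a vertex, and by the claim its fixed subtree is bounded.

The group $W=\Gamma\cap\pi(\mu(A\times A))$ is normal in $\Gamma_T$, and $G_+G_-$ has finite index in $s(W)$.
Hence the fixed subtree of $s(W)$ is non-empty, bounded, and invariant under $s(\Gamma_T)$.
Thus $s(\Gamma_T)$ has a bounded orbit and fixes a vertex.
\end{proof}

For each loop splitting $T$, choose a vertex $v_T$ fixed by $s(\Gamma_T)$.
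We will see in Section~\ref{section_sum} that it is unique.
Take a decomposition $F=A*\langle t\rangle$ defining $T$ in which $A$ is the stabilizer of $v_T$.
Let $K$ be a characteristic subgroup of finite index in $A$ with $\pi(\mu(K\times K))\subset\Gamma$, and let $m$ be the exponent of $A/K$.
By Lemma~\ref{lem_fixed_edges},
\begin{equation}\label{eq_theta}
s([\mu(g,h)])=\iota_{\theta_+(g)\theta_-(h)}\,\mu(g,h)\qquad(g,h\in K)
\end{equation}
for two homomorphisms $\theta_\pm\colon K\to A$ whose images commute.
We write $\langle\!\langle g\rangle\!\rangle$ for the class of $g\in A$ in $H_1(A;\Q)$.

\begin{lem}\label{lem_weights}
There are rational numbers $d_+$ and $d_-$ such that
\[
\langle\!\langle\theta_\pm(a^l)\rangle\!\rangle=l\,d_\pm\langle\!\langle a\rangle\!\rangle
\]
for every primitive element $a\in A$ and every multiple $l$ of $m$.
At least one of $d_+$ and $d_-$ is zero.
\end{lem}

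\begin{proof}
Let $\theta$ be either of $\theta_\pm$.
For $g\in A$, put $\Theta(g)=\frac1m\langle\!\langle\theta(g^m)\rangle\!\rangle$.

Extend each $\psi\in\Aut(A)$ to $F$ by fixing $t$, and let $\Delta$ be the subgroup of finite index in $\Aut(A)$ on which $[\psi]\in\Gamma$.
For $\psi\in\Delta$, the automorphism $s([\psi])$ fixes $v_T$, so it equals $\iota_z\psi$ for some $z\in A$.
Conjugating~(\ref{eq_theta}) by it, we obtain $\theta(\psi(g))=z\psi(\theta(g))z^{-1}$ for $g\in K$.
Hence
\begin{equation}\label{eq_equivariance}
\Theta(\psi(g))=\psi_*\Theta(g)\qquad(\psi\in\Delta,\ g\in A).
\end{equation}

Let $a$ be primitive, and extend it to a basis of $A$.
For every other element $b$ of this basis, $\Delta$ contains an automorphism which sends $b$ to $ba^l$ for some $l>0$ and fixes the rest of the basis.
By~(\ref{eq_equivariance}), this automorphism fixes $\Theta(a)$, so the $b$-coordinate of $\Theta(a)$ vanishes.
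Thus $\Theta(a)=d(a)\langle\!\langle a\rangle\!\rangle$ for some $d(a)\in\Q$.
The function $d$ is $\Delta$-invariant by~(\ref{eq_equivariance}).
Since $\Aut(A)$ is transitive on primitive elements, $d$ takes only finitely many values.

We show that $d$ is constant.
Let $a$ and $c$ be distinct elements of a basis of $A$.
Choose a positive multiple $l$ of $m$ such that the automorphism which sends $a$ to $ac^l$ and fixes the rest of the basis lies in $\Delta$.
Then $d(ac^l)=d(a)$.
All factors in the identity
\[
(ac^l)^m=(ac^la^{-1})(a^2c^la^{-2})\cdots(a^mc^la^{-m})\,a^m
\]
lie in $K$.
Applying $\theta$ and comparing $c$-coordinates in homology, we find
\begin{equation}\label{eq_mean}
d(a)=\frac1m\sum_{j=1}^m d(a^jca^{-j}).
\end{equation}
The last term of the sum is $d(c)$, because $a^m\in K$.
Hence, if $d$ attains its maximum at $a$, then it attains it at $c$.

The rank of $A$ is at least two, so any two bases of $A$ are joined by a sequence of Nielsen moves in which consecutive bases have an element in common.
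It follows that $d$ attains its maximum at every primitive element.
This proves the first statement.

For distinct elements $a$ and $c$ of a basis, $\theta_+(a^m)$ and $\theta_-(c^m)$ commute.
They therefore lie in a common cyclic subgroup, and their homology classes are linearly dependent.
Hence $d_+d_-=0$.
\end{proof}

We call $d(\eta_\pm)=d_\pm$ the \textit{weight} of the end $\eta_\pm$, and put $w(T)=d_++d_-$.
Given $v_T$, the weights do not depend on $K$.
They do not depend on $t$ either.
Indeed, replacing $t$ by an element of $AtA$ only conjugates the arguments $g$ and $h$ of $\mu$, and replacing $t$ by $t^{-1}$ interchanges both the arguments and the ends.

\subsection{Computation of the weights}\label{section_sum}

In a marked graph, we give each end of an edge $e$ the weight of the corresponding end of $T_e$.

\begin{lem}\label{lem_sum}
Let $X$ be a marked graph with a loop $a$ at a vertex $y$, and let $H$ be the set of ends at $y$ of the edges other than $a$.
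\begin{enumerate}
\item Either $\sum_{\eta\in H}d(\eta)=1$, or $d(\eta)\in\{0,1\}$ for all $\eta\in H$.
\item If $X$ is a rose, then $\sum_{\eta\in H}d(\eta)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the notation of Section~\ref{section_loop_twists}.
The subgroup $\Lambda=\{k\in\Z^H\mid[D_k]\in\Gamma\}$ has finite index and contains $\mathbf 1$.
The finitely generated group $G=\{s([D_k])\mid k\in\Lambda\}$ acts on $S=S(X,a)$.

For each edge $e\neq a$ of $X$, let $S_e$ be the preimage of the vertex $v_{T_e}$ under $S\to T_e$.
It is a subtree with no edge over $e$, and it is $G$-invariant because $G\subset s(\Gamma_{T_e})$.
The axis of a hyperbolic element of $G$ would lie in every $S_e$, and so would contain no edge.
Hence all elements of $G$ are elliptic.
Therefore the fixed subtree $\Phi$ of $G$ is non-empty, and it meets every $S_e$.

If a vertex of $\Phi$ does not lie over $y$, then its stabilizer in $F$ is trivial, and the edges at this vertex lie over distinct ends of $X$.
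Since $G$ acts trivially on $S/F$, all these edges belong to $\Phi$.
As $X-e$ is connected, it follows that $\Phi\cap S_e$ contains a vertex over $y$.

Let $\tilde y$ be any vertex of $\Phi$ over $y$, and use it to define the automorphisms $D_k$.
By Lemma~\ref{lem_D}~(1) and~(2), there is a linear function $\xi_{\tilde y}\colon\Q^H\to\Q$ such that
\[
s([D_k])=\iota_a^{\xi_{\tilde y}(k)}D_k\quad(k\in\Lambda),\qquad \xi_{\tilde y}(\mathbf 1)=1.
\]
Suppose that $\eta\in H$ is an end of $e$ and that $\tilde y\in S_e$.
Then $\pi_1(X-e,y)$ is the stabilizer of $v_{T_e}$.
Comparing Lemma~\ref{lem_D}~(3) with~(\ref{eq_theta}), we see that $\theta_+(a^l)=a^{\xi_{\tilde y}(l\delta_\eta)}$ for sufficiently divisible $l$.
Thus
\begin{equation}\label{eq_compare}
d(\eta)=\xi_{\tilde y}(\delta_\eta)\qquad\text{whenever }\tilde y\in\Phi\cap S_e.
\end{equation}

If $\Phi$ has no edge, then it is a single vertex $\tilde y$ over $y$, which lies in every $S_e$.
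In this case~(\ref{eq_compare}) gives $\sum_{\eta\in H}d(\eta)=\xi_{\tilde y}(\mathbf 1)=1$.

Suppose that $\Phi$ has an edge.
Then every vertex $\tilde y\in\Phi$ over $y$ is incident to an edge of $\Phi$, lying over some end $\eta'\in H$.
By Lemma~\ref{lem_D}~(2), the function $\xi_{\tilde y}$ is the coordinate function $k\mapsto k_{\eta'}$.
Hence~(\ref{eq_compare}) gives $d(\eta)\in\{0,1\}$ for all $\eta\in H$, and (1) is proved.

Suppose moreover that $X$ is a rose.
Then all vertices of $\Phi$ lie over $y$.
The end $\eta'$ is determined by $\xi_{\tilde y}$, so all edges of $\Phi$ at $\tilde y$ lie over the same edge of $X$.
Since $\Phi$ is connected, all its edges lie over a single edge $e_0$.
By~(\ref{eq_compare}), we have $w(T_{e_0})=1$ and $w(T_e)=0$ for $e\neq a,e_0$.
This proves (2).
\end{proof}

\begin{lem}\label{lem_value}
For every loop splitting $T$, one end of $T$ has weight $\frac1{n-1}$ and the other has weight zero.
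Moreover, $v_T$ is the only vertex fixed by $s(\Gamma_T)$.
\end{lem}

\begin{proof}
Consider a graph with two vertices $x$ and $y$, a loop $a$ at $y$, and $n$ edges $e_1,\dots,e_n$ joining $x$ to $y$.
Since $\Aut(F)$ is transitive on loop splittings, we can mark this graph so that $T=T_{e_1}$.
Collapsing $e_j$ gives a rose, so Lemma~\ref{lem_sum}~(2) gives
\[
\sum_{i\neq j}w(T_{e_i})=1\qquad(1\leq j\leq n).
\]
Hence $w(T_{e_i})=\frac1{n-1}$ for all $i$.
The first statement now follows from Lemma~\ref{lem_weights}.

If $s(\Gamma_T)$ fixed another vertex, it would fix an edge at $v_T$.
By Lemma~\ref{lem_fixed_edges}, the element $\theta_+(g)\theta_-(h)$ would then be conjugate to $g$ for all $g,h\in K$, or to $h$ for all $g,h\in K$.
In both cases $w(T)=1$, which is impossible for $n\geq 3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_orientation}]
For each loop splitting, choose the end of non-zero weight.
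By Lemma~\ref{lem_value}, the weights depend only on $s$.
For $\gamma\in\Gamma$, the automorphism $s(\gamma)$ conjugates $s(\Gamma_T)$ to $s(\Gamma_{\gamma T})$.
It therefore carries the unique fixed vertex, the twists, and the identity~(\ref{eq_theta}) for $T$ to those for $\gamma T$.
Hence the choice is $\Gamma$-invariant.

Let $X$ be a Nielsen graph, and let $i$ be the indegree of its trivalent vertex $x$.
Apply Lemma~\ref{lem_sum}~(1) to one of the loops at $y$.
Each of the other $n-3$ loops has one end of non-zero weight, and $3-i$ of the three remaining edges have their end of non-zero weight at $y$.
Thus exactly $n-i$ elements of $H$ have weight $\frac1{n-1}$, and the others have weight zero.
Since $\frac1{n-1}\notin\{0,1\}$, we obtain $n-i=n-1$ or $n-i=0$.
As $i\leq 3$, the second case occurs only for $n=i=3$.
\end{proof}

\section{Liftable subgroups of finite index}\label{section_liftable}

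\subsection{Proof of Theorem~\ref{thm_split}}

For $n=2$, a free subgroup of finite index in $\Out(F_2)$ is liftable.
For $n=3$, Proposition~\ref{prop_action} gives a liftable subgroup of index eight.

Let $n\geq 4$, and suppose that a subgroup of finite index is liftable.
Let $X$ be the graph obtained from a cycle of length $2n-2$ by joining each pair of opposite vertices by an edge, with any marking.
It is trivalent, with $2n-2$ vertices and $3n-3$ edges.
Orient $X$ by Proposition~\ref{prop_orientation}.

Let $x$ be a vertex of $X$.
Deleting $x$ and its three edges leaves a connected graph, and collapsing a spanning tree of that graph turns $X$ into a Nielsen graph with trivalent vertex $x$.
The orientations are compatible with this collapse, so $x$ has indegree one in $X$.
This holds for every vertex.
Hence $X$ has as many edges as vertices, that is, $3n-3=2n-2$, which is a contradiction.
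\qed

\subsection{Proof of Theorem~\ref{thm_three}}

Let $\Omega$ be the set constructed in Section~\ref{section_three}.
By Proposition~\ref{prop_action}, it has eight elements, $\Out(F_3)$ acts on it transitively, and every subgroup which fixes one of its elements is liftable.

Conversely, let $\Gamma$ be a liftable subgroup of finite index in $\Out(F_3)$.
Let $\sigma$ be the $\Gamma$-invariant system of orientations given by Proposition~\ref{prop_orientation}.
In a Nielsen graph, the trivalent vertex has odd indegree.
The graph has four edges, so the other vertex has odd indegree too.
Thus $\sigma$ is odd on every Nielsen graph, as well as on every rose.

Fix a rose, and let $\omega\in\Omega$ be the element which agrees with $\sigma$ on it.
Both $\omega$ and $\sigma$ are compatible with collapses.
By Lemma~\ref{lem_collapse}, if they agree on one collapse of a Nielsen graph, then they agree on the Nielsen graph, and hence on all its collapses.
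By Lemma~\ref{lem_nielsen}, they agree on every rose.
Since $\sigma$ is $\Gamma$-invariant, $\gamma\omega$ also agrees with $\sigma$ on every rose for each $\gamma\in\Gamma$.
An element of $\Omega$ is determined by its value on one rose, so $\gamma\omega=\omega$.
Therefore $\Gamma$ fixes $\omega$.
\qed

\begin{thebibliography}{99}

\bibitem{ABKS}
Y.~An, M.~Baker, G.~Kuperberg, and F.~Shokrieh, \emph{Canonical representatives for divisor classes on tropical curves and the matrix-tree theorem}, Forum Math. Sigma \textbf{2} (2014), e24.

\bibitem{Birman}
J.~S.~Birman, \emph{Mapping class groups and their relationship to braid groups}, Comm. Pure Appl. Math. \textbf{22} (1969), 213--238.

\bibitem{Bogopolski-Puga}
O.~V.~Bogopolski and D.~V.~Puga, \emph{Embedding the outer automorphism group $\Out(F_n)$ of a free group of rank $n$ in the group $\Out(F_m)$ for $m>n$}, Algebra Logic \textbf{41} (2002), 69--73.

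\bibitem{BV1}
M.~R.~Bridson and K.~Vogtmann, \emph{Automorphism groups of free groups, surface groups and free abelian groups}, in: Problems on mapping class groups and related topics, Proc. Sympos. Pure Math. \textbf{74}, Amer. Math. Soc., 2006, 301--316.

\bibitem{BV2}
M.~R.~Bridson and K.~Vogtmann, \emph{Abelian covers of graphs and maps between outer automorphism groups of free groups}, Math. Ann. \textbf{353} (2012), 1069--1102.

\bibitem{Chen-Salter}
L.~Chen and N.~Salter, \emph{The Birman exact sequence does not virtually split}, Int. Math. Res. Not. IMRN.

\bibitem{Culler-Vogtmann}
M.~Culler and K.~Vogtmann, \emph{Moduli of graphs and automorphisms of free groups}, Invent. Math. \textbf{84} (1986), 91--119.

\bibitem{Khramtsov}
D.~G.~Khramtsov, \emph{Outer automorphisms of free groups} (Russian), in: Group-theoretic investigations, Akad. Nauk SSSR Ural. Otdel., Sverdlovsk, 1990, 95--127.

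\bibitem{Kielak}
D.~Kielak, \emph{Low-dimensional free and linear representations of $\Out(F_3)$}, J. Group Theory \textbf{18} (2015), 913--949.

\bibitem{Levitt}
G.~Levitt, \emph{Automorphisms of hyperbolic groups and graphs of groups}, Geom. Dedicata \textbf{114} (2005), 49--70.

\bibitem{Mess}
G.~Mess, \emph{Unit tangent bundle subgroups of the mapping class groups}, preprint, IH\'ES, 1990.

\bibitem{Serre}
J.-P.~Serre, \emph{Trees}, Springer-Verlag, 1980.

\end{thebibliography}

\end{document}
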